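\documentclass{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\Ubar}{\overline U}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\PMod}{\operatorname{PMod}}
\newcommand{\re}{\operatorname{Re}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Question}{Question}
\newtheorem*{NNTheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}

\title[Property (T) for strata]{Property (T) for the monodromy of strata of Abelian differentials in large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

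\begin{abstract}
We prove that the monodromy group of every non-hyperelliptic component of every stratum of Abelian differentials of genus $g\ge 250$ has Kazhdan's property (T). These groups are the framed mapping class groups, which have infinite index in the mapping class group. It follows that the branched covers of a square-tiled surface in such a component are organized into expander graphs, and that no full locus of branched covers of the component has a Forni subspace.

The proof attaches to an affine action on a Hilbert space a compatible system of holomorphic forms on families of stable curves. A residue computation in genus zero shows that these forms vanish on small subsurfaces. A theorem of Graber and Vakil on tautological classes then carries the vanishing to the whole stratum.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statements of main results}

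This paper is about the group that governs the topology of translation surfaces of large genus. We begin with two classical families of groups against which it should be measured.
\medskip

\noindent\textbf{Integer matrices.}
A finitely generated group has \emph{Kazhdan's property} (T) if each of its affine isometric actions on a Hilbert space has a fixed point. The group $\operatorname{SL}(2,\Z)$, which describes flat tori, is virtually free and does not have this property. The groups $\operatorname{Sp}(2g,\Z)$ with $g\ge2$ do. Property (T) controls all subgroups of finite index at once: they have finite abelianization, and their Schreier graphs are expanders. See~\cite{BHV} for this theory.
\medskip

\noindent\textbf{Mapping class groups.}
Property (T) for $\operatorname{Aut}(F_n)$ with $n\ge6$ was proved by M.~Kaluba, D.~Kielak and P.~Nowak~\cite{KKN}. For the mapping class group $\Mod_g$ the question is tied to the conjectures of N.~Ivanov and of A.~Putman and B.~Wieland~\cite{PW}. It was still listed as open in~\cite{No}, where property (T) is proved for certain quotients of $\Mod_g$. A very recent preprint of Yang~\cite{Ya} announces in its title a complete classification of the mapping class groups with property (T).
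\medskip

\noindent\textbf{Square-tiled surfaces and the monodromy of a stratum.}
V.~Delecroix, \'E.~Goujard, P.~Zograf and A.~Zorich~\cite{DGZZ} described the $\Mod_g$-orbit of a random multicurve in large genus, or equivalently the cylinder decomposition of a random square-tiled surface. They conjectured that in large genus all non-hyperelliptic components of strata of Abelian differentials obey one and the same law.

Inside a connected component $\cH$ of a stratum, the part of $\Mod_g$ is played by the \emph{monodromy group} $\Gamma_\cH$. This is the image of the orbifold fundamental group of $\cH$ in the mapping class group of the surface punctured at the zeros. M.~Kontsevich and A.~Zorich~\cite{KZ} expected the groups attached to strata to resemble mapping class groups. A.~Calderon and N.~Salter~\cite{CS} proved that for $g\ge5$ and non-hyperelliptic $\cH$ the group $\Gamma_\cH$ is the stabilizer of a framing of the punctured surface. It has infinite index, so it inherits no rigidity from the ambient group.

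\begin{Question}
Are the monodromy groups of strata rigid in large genus?
\end{Question}

The answer is the same for all non-hyperelliptic components. We allow marked regular points, counted as zeros of order $0$; a component is called non-hyperelliptic if it is so after these points are forgotten.

\begin{Theorem}\label{th:main}
Let $\cH$ be a non-hyperelliptic connected component of a stratum of holomorphic Abelian differentials of genus $g\ge250$. Then $\Gamma_\cH$ has property~{\rm(T)}.
\end{Theorem}

Hyperelliptic components have to be excluded, since their monodromy groups virtually surject onto free groups. We have not tried to optimize the number $250$.
\medskip

\noindent\textbf{Branched covers.}
Fix a surface $X\in\cH$, for instance a square-tiled one. The group $\Gamma_\cH$ permutes the finitely many covers of $X$ of degree $N$ branched over the zeros.

\begin{Corollary}\label{cor:exp}
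Let $\cH$ be as in Theorem~\ref{th:main}. Every subgroup of finite index in $\Gamma_\cH$ has finite abelianization. For a fixed finite generating set, the connected components of the Schreier graphs of $\Gamma_\cH$ on the covers of $X$ have a spectral gap independent of $N$.
\end{Corollary}

Letting $X$ vary in all of $\cH$, a connected cover $\widehat X\to X$ branched over the zeros sweeps out a \emph{full locus of covers}. Its \emph{Forni subspace} is the largest flat subbundle of $H^1(\widehat X;\R)$ with relatively compact monodromy, see~\cite{AEM}. In low genus it can be nonzero: the square-tiled surfaces with completely degenerate Lyapunov spectrum~\cite{FMZ} are branched covers of a torus.

\begin{Corollary}\label{cor:forni}
Let $\cH$ be as in Theorem~\ref{th:main}. The Forni subspace of every full locus of covers of $\cH$ is zero, whatever the degree and the branching of the cover.
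\end{Corollary}

The monodromy group of the principal stratum surjects onto $\Mod_g$. So Theorem~\ref{th:main} also contains property (T) for $\Mod_g$ with $g\ge250$, for which we claim no priority.
\medskip

\noindent\textbf{Approach: from affine actions to holomorphic forms.}
Fix an affine isometric action of $\Gamma_\cH$. To every algebraic family of stable curves whose monodromy preserves the framing we attach a holomorphic $1$-form with values in the Hilbert space. These forms are compatible with degeneration, and their energies on algebraic curves are intersection numbers. We must show that the form on $\cH$ is zero.

The first step takes place on a sphere with four holes. We attach a pair of pants to it, with a boundary curve of order $m$, and differentiate in the smoothing parameter of the new node. This gives a vector $\rho(m)$. The residue theorem gives $\rho(2m)=2\rho(m)$, while the energy bounds $\rho(m)$ independently of $m$. On a fixed surface $m$ can be arbitrarily large, and this forces the form on the sphere to vanish.

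The second step extends the vanishing to families that leave a subsurface of genus $30$ at rest. The third is an induction over stable graphs: an ample curve class on a stratum can be moved into the boundary, where the surface falls into smaller pieces.
\medskip

\noindent\textbf{Earlier work and sources of the method.}
The use of harmonic maps into Hilbert spaces to detect property (T) is due to N.~Mok~\cite{Mo}, N.~Korevaar and R.~Schoen~\cite{KS}, and Y.~Shalom~\cite{Sh}. Section~\ref{s:hodge} adapts to infinite rank the $L^2$ theory of S.~Zucker~\cite{Zu} and K.~Timmerscheidt~\cite{Ti}. A.~Landesman and D.~Litt~\cite{LL} applied Hodge theory to unitary local systems on moduli spaces whose rank is small compared with the genus. Our treatment of Dehn twists is a quantitative form of an argument of M.~Bridson~\cite{Br}, close to Serre's argument for central extensions~\cite[\S1.7]{BHV}. For congruence covers of strata, M.~Magee~\cite{Ma} obtained a uniform spectral gap from property (T) of the symplectic group. We know the preprint~\cite{Ya} only by its title. We use nothing from it and have not been able to compare methods.
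\medskip

\noindent\textbf{Structure of the paper.}
Section~\ref{s:back} collects the results that we quote. Section~\ref{s:hodge} develops the Hodge theory, and Section~\ref{s:fam} applies it to families of stable curves. Section~\ref{s:room} contains the first two steps. Section~\ref{s:proofs} contains the induction and the proofs of the statements above. Section~\ref{s:q} lists what remains open.

\section{Background material}\label{s:back}

\subsection{Property (T)}
Let a group act orthogonally on a real Hilbert space $V$. A \emph{cocycle} is a map $b$ to $V$ with $b(\gamma\delta)=b(\gamma)+\gamma b(\delta)$. A \emph{coboundary} is a cocycle $\gamma\mapsto\gamma v-v$.

\begin{NNTheorem}[{\cite[Theorem 6.1]{Sh}}]
A finitely generated group has property {\rm(T)} if, in every orthogonal representation, every cocycle is a pointwise limit of coboundaries.
\end{NNTheorem}

The condition says that the affine action $v\mapsto\gamma v+b(\gamma)$ has almost fixed points. It suffices to check it on a subgroup of finite index: pass to a normal one and average over cosets.

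\subsection{Framed surfaces}
Throughout, $S$ is a compact connected oriented surface of genus $g\ge250$ with nonempty boundary, and $\phi$ is a \emph{framing} of $S$, that is, a nowhere vanishing vector field. A \emph{piece} is a connected subsurface $\Sigma$ with $\chi(\Sigma)<0$ and non-contractible boundary curves. Let $\Lambda(\Sigma)\subset\Mod(\Sigma)$ be the stabilizer of the homotopy class of $\phi|_\Sigma$ relative to $\partial\Sigma$. It maps to $\Lambda=\Lambda(S)$ by extension by the identity. We write $\PMod(\Sigma)$ for the pure mapping class group of the interior of $\Sigma$.

Let $\phi(c)$ be the winding number of an oriented simple closed curve $c$. The \emph{order} of a boundary curve of $\Sigma$, oriented with $\Sigma$ on its left, is $-1-\phi(c)$. For the horizontal framing of an Abelian differential this is the order of the corresponding zero. The orders of a piece of genus $k$ add up to $2k-2$, and the orders of the two sides of a curve add up to $-2$. A curve is \emph{admissible} if $\phi(c)=0$, that is, if its order is $-1$. We assume that all boundary curves of $S$ have order $\ge0$.

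Relative classes of framings form a torsor over $H^1(\Sigma,\partial\Sigma)\cong H_1(\Sigma)$. A multitwist $\prod T_{c_i}^{k_i}$ changes $\phi$ by
\begin{equation}\label{eq:twist}
\pm\sum k_i\,\phi(c_i)\,[c_i].
\end{equation}

\begin{NNTheorem}[O.~Randal-Williams~\cite{RW}]
On a surface of genus at least $2$, the framings with given boundary values form two mapping class group orbits, distinguished by a generalized Arf invariant. If a piece $\Sigma$ has genus at least $30$, then $\Lambda(\Sigma)$ has finite abelianization.
\end{NNTheorem}

\begin{NNTheorem}[{A.~Calderon, N.~Salter~\cite[Theorems A and B(II), \S5]{CS}}]
{\rm(i)} For a non-hyperelliptic component $\cH$ of genus at least $5$, the group $\Gamma_\cH$ is the stabilizer of the free homotopy class of the horizontal framing.

{\rm(ii)} Let $R$ be a piece of genus at least $5$. Let $R^+$ be obtained by attaching to $R$ a band, and let $d\subset R^+$ be an admissible curve which runs once over the band. Then $\Lambda(R^+)$ is generated by $\Lambda(R)$ and $T_d$.
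\end{NNTheorem}

Part (i) extends to marked regular points by the Birman exact sequence.

\begin{Lemma}\label{l:lift}
{\rm(a)} If at most one boundary curve of $\Sigma$ is admissible, the image of $\Lambda(\Sigma)$ in $\PMod(\Sigma)$ is a normal subgroup of finite index in the stabilizer of the free homotopy class of $\phi|_\Sigma$.

{\rm(b)} For every piece $\Sigma$, this image contains all classes obtained by pushing punctures of order $0$.
\end{Lemma}

\begin{proof}
(a) A class that preserves $\phi$ freely changes it by an element of the span of the boundary curves in $H_1(\Sigma)$. This defines a homomorphism, and by~\eqref{eq:twist} the boundary twists map onto a subgroup of finite index of that span.

(b) The framing extends over discs capping the curves $x_i$ of order $0$. So a push changes it by a combination of the $[x_i]$. Since $\phi(x_i)=-1$, twists along the $x_i$ correct this.
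\end{proof}

\begin{Definition}
Let $R$ be a piece of genus at least $10$ and $C$ one of its boundary curves. A \emph{hub} at $C$ is a planar piece $Q\subset R$ with $R\setminus Q$ connected, bounded by $C$ and by two to five interior curves of $R$, called its \emph{legs}. The order of a leg is its order in $Q$.
\end{Definition}

\begin{Lemma}\label{l:hub}
There is a hub at $C$ with any prescribed orders of legs, provided that they add up, with the order of $C$, to $-2$. Two hubs at $C$ with the same orders are carried to each other, leg by leg, by an element of $\Lambda(R)$.
\end{Lemma}

\begin{proof}
All hubs with a given number of legs are equivalent under $\Mod(R)$. Fix one, $Q$. Framings of $Q$ relative to $C$ are classified by the orders of the legs. Each extends to $R$ with the given boundary values, because $R\setminus Q$ is connected. The extensions form two orbits under $\Mod(R\setminus Q)$. The Arf invariant of $R$ takes both values on them, as one sees by changing the framing on a handle, so it separates the two orbits. Thus framings of $R$ with the Arf invariant of $\phi$ and prescribed orders on $Q$ exist and form one $\Mod(R\setminus Q)$-orbit. All of them lie in the $\Mod(R)$-orbit of $\phi$, which gives both claims.
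\end{proof}

\subsection{Moduli spaces of stable curves}
The class $\kappa_1$ on $\Mbar_{k,\ell}$ is tautological and ample~\cite{Co}.

\begin{NNTheorem}[{T.~Graber, R.~Vakil~\cite[Theorem $\star$]{GV}}]
A tautological class of codimension $i$ in the rational Chow ring of $\Mbar_{k,\ell}$ vanishes on the open set of curves with fewer than $i-k+1$ components of genus $0$.
\end{NNTheorem}

For integers $m_1,\dots,m_\ell$ with sum $2k-2$, let $W\subset\Mbar_{k,\ell}$ be the locus where $\omega_X\cong\mathcal O_X(\sum m_ip_i)$. A curve in $W$ carries a differential, unique up to scale, with simple poles at all nodes. Its horizontal vector field is parallel on the half-cylinders at the nodes. It therefore defines a free homotopy class of framings on the topological smoothing of $X\setminus\{p_i\}$, for which the pinched curves are admissible. We use the following facts from~\cite{BCGGM}.

\begin{itemize}
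\item[(W1)] Smooth curves are dense in $W$, and every component of $W$ has dimension at least $2k-3+\ell$.
\item[(W2)] Let smooth curves in $W$ degenerate to a stable curve $X$. Separate $X$ at the nodes whose vanishing cycles are not admissible, and call the resulting connected curves \emph{blocks}. On each block the suitably rescaled differentials converge to a differential with simple poles at the remaining nodes, and without zeros or poles outside the special points.
\end{itemize}

Thus each block lies in a locus $W$ of its own, and its framing is the restriction of the framing of the nearby smooth curves.

\section{Harmonic forms of affine actions}\label{s:hodge}

\subsection{Cocycles on cyclic subgroups}
For an orthogonal operator $\gamma$, a vector $v$ and a cocycle $b$ put
\[
\|v\|_\gamma^2=\sup_{\epsilon>0}\big\langle(|1-\gamma|+\epsilon)^{-1}v,v\big\rangle,
\qquad N(\gamma)=\|b(\gamma)\|_\gamma .
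\]
We have $\|(\gamma-1)v\|_\gamma\le\sqrt2\|v\|$. If $N(\gamma)<\infty$, then $b(\gamma)\perp\ker(1-\gamma)$.

Let $\gamma_1,\dots,\gamma_r$ commute and have finite $N$. Realize $V_\C$ as a space $L^2(\Omega)$ on which they act by multiplication. Since $(\gamma_i-1)b(\gamma_j)=(\gamma_j-1)b(\gamma_i)$, there is a measurable function $\xi$, not necessarily in $L^2$, such that on the group they generate
\begin{equation}\label{eq:xi}
b(\gamma)=(\gamma-1)\xi,\qquad N(\gamma)^2=\int_\Omega|1-\gamma|\,|\xi|^2 .
\end{equation}

\begin{Lemma}\label{l:N}
{\rm(a)} We have $N(\gamma^{-1})=N(\gamma)$ and $N(\delta\gamma\delta^{-1})\le N(\gamma)+\sqrt2\|b(\delta)\|$. If $\gamma,\delta$ commute, then $N(\gamma\delta)\le N(\gamma)+N(\delta)$. If $N(\gamma^k)<\infty$ for some $k\ge1$, then $N(\gamma)<\infty$.

{\rm(b)} If $\gamma$ is central in a group with finite abelianization, then $N(\gamma)<\infty$ for every cocycle of this group.
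\end{Lemma}

\begin{proof}
(a) The first three claims follow from~\eqref{eq:xi} and from $b(\delta\gamma\delta^{-1})=\delta b(\gamma)+(1-\delta\gamma\delta^{-1})b(\delta)$. For the last, split the spectrum of $\gamma$. Near $1$ the operator $1+\gamma+\dots+\gamma^{k-1}$ is invertible, and away from $1$ so is $1-\gamma$.

(b) By (a) we may assume that $\gamma$ is a product of commutators of elements of a finite set $E$. The function $f(\delta)=\langle\delta v-v,v\rangle$ satisfies
\[
f(\delta\delta')-f(\delta)-f(\delta')=\langle\delta'v-v,\delta^{-1}v-v\rangle .
\]
Hence $|f(\gamma)|\le C\sum_{\delta\in E}\|\delta v-v\|^2$. Split $V_\C$ into $\ker(1-\gamma)$ and the spectral subspaces of $\gamma$ for the arcs $2^{-j-1}\pi<\pm\arg\le2^{-j}\pi$. These subspaces are invariant under the group.

On the subspace of an arc, the component $b'$ of $b$ is the coboundary of $v=(\gamma-1)^{-1}b'(\gamma)$, and $|f(\gamma)|\ge c\,2^{-j}\|v\|^2$. So $\|b'(\gamma)\|_\gamma^2\le C\sum_E\|b'(\delta)\|^2$, and we sum over the arcs. On $\ker(1-\gamma)$ the component of $b(\gamma)$ is an invariant vector, because $\gamma$ is central. The projection of $b$ to the invariant vectors is a homomorphism, so this component is zero.
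\end{proof}

\subsection{Forms of finite energy}
Let $U$ be a smooth connected quasi-projective variety of dimension $d$. A \emph{good compactification} is a smooth projective $\Ubar\supset U$ whose boundary is a simple normal crossing divisor. Fix one, with a K\"ahler metric $\omega_0$. Let $\pi_1U$ act orthogonally on $V$. All forms below are equivariant forms on the universal cover $\widetilde U$. A form has \emph{finite energy} if it is square integrable on $U$ for $\omega_0$.

\begin{Lemma}\label{l:local}
Let $\alpha$ be a closed holomorphic $V_\C$-valued $1$-form of finite energy. Take local coordinates on $\Ubar$ in which the boundary lies in $\{t_1\cdots t_d=0\}$. Write the monodromy around $t_j=0$ as $e^{2\pi iA_j}$, with the spectral measure of $A_j$ carried by $[0,1)$. Then near the origin
\[
\alpha=t_1^{A_1}\cdots t_d^{A_d}\sum_ja_j\,\frac{dt_j}{t_j},
\]
where $a_j$ is holomorphic and $a_j|_{t_j=0}\perp\ker A_j$. Moreover
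\begin{equation}\label{eq:nu}
\|\alpha\|\le\sum_j\nu(|t_j|)\Big|\frac{dt_j}{t_j}\Big|
\quad\text{with $\nu$ nondecreasing and}\quad
\int_0\nu(r)^2\,\frac{dr}r<\infty .
\end{equation}
\end{Lemma}

\begin{proof}
The formula defines single-valued functions $a_j=\sum_na_{j,n}t^n$ on the punctured unit polydisc. Closedness means $(A_l+n_l)a_{j,n}=(A_j+n_j)a_{l,n}$. After integration over the angles, finite energy gives
\[
I_{j,n}=\int_0^1\|r^{A_j+n_j}a_{j,n}\|^2\,\frac{dr}r<\infty .
\]
So $a_{j,n}=0$ if $n_j<0$, and $a_{j,n}\perp\ker A_j$ if $n_j=0$. If $n_l<0$, then $A_l+n_l$ is injective, and closedness gives $a_{j,n}=0$ for all $j$. Thus the $a_j$ are holomorphic. Finite energy now gives $I_{j,n}\le C\prod_l(n_l+2)$. On the polydisc of radius $1/2$ take
$\nu(r)=\sum_{j,n}2^{n_j-|n|}\|r^{A_j+n_j}a_{j,n}\|$.
Its norm in $L^2((0,\frac12),dr/r)$ is at most $\sum 2^{-|n|}I_{j,n}^{1/2}<\infty$.
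\end{proof}

In particular, if $\Pi$ is the orthogonal projection onto a subspace fixed by the local monodromy, then $\Pi\alpha$ extends holomorphically over the polydisc.

Let $D$ be a boundary component and $D^\circ$ the complement in $D$ of the other components. Let $P$ be the projection onto the vectors fixed by the meridian of $D$. The \emph{boundary value} $\alpha_D$ is the restriction of $P\alpha$ to $D^\circ$. If $D=\{t_1=0\}$, then $|t_1|^{A_1}\to P$ strongly as $t_1\to0$. So $\alpha_D$ is also the limit of the tangential part of $\alpha$, and it satisfies~\eqref{eq:nu}.

\subsection{Existence and uniqueness}
A cocycle of $\pi_1U$ is \emph{tame} if $N$ is finite on the meridians. Choose finitely many generators $\delta$ and one meridian $m$ for each boundary component, and put
\[
\|b\|^2=\sum_\delta\|b(\delta)\|^2+\sum_mN(m)^2 .
\]
Two tame cocycles are \emph{equivalent} if their difference is a limit of coboundaries in this norm. A closed form $dF$ has a \emph{period cocycle}, defined up to coboundaries by $F(\gamma x)=\gamma F(x)+b(\gamma)$.

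\begin{Proposition}\label{p:hodge}
For every tame cocycle $b$ there is a unique closed holomorphic $V_\C$-valued $1$-form $\alpha$ of finite energy such that the period cocycle of $\re\alpha$ is equivalent to $b$.
\end{Proposition}

We call $\alpha$ the \emph{harmonic form} of $b$. If $\alpha=0$, then $b$ is a pointwise limit of coboundaries.

\begin{proof}
Let $\omega_P\ge\omega_0$ be a complete K\"ahler metric on $U$ of Poincar\'e type~\cite{Zu}. We prove two estimates.

\emph{From forms to cocycles.} Let $dF$ be smooth of finite energy, and normalize $F$ to have mean zero on a fixed ball in $\widetilde U$. We claim that its period cocycle satisfies $\|b\|\le C\|dF\|_{\omega_0}$. The Poincar\'e inequality bounds the $b(\delta)$, and the $L^2$ norm of $F$ on compact sets. Near a general point of a boundary component use coordinates $t_1=e^{2\pi i(x+iy)}$ and $w$. Put
\[
p=F(x+1,y,w)-F(x,y,w)=(m-1)F+b(m).
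\]
Since $\partial_yp=(m-1)\partial_yF$, the $y$-derivative of $\langle(|1-m|+\epsilon)^{-1}p,p\rangle$ is at most $2\|p\|\,\|\partial_yF\|$ in modulus. Hence
\[
\|p(x,y_0,w)\|_m^2\le\int_{y_0}^\infty\big(\|p\|^2+\|\partial_yF\|^2\big)\,dy .
\]
Now use $N(m)\le\|p\|_m+\sqrt2\|F\|$ and $p=\int_x^{x+1}\partial_xF$, and average over $(x,y_0,w)$ in a compact box.

\emph{From cocycles to forms.} We claim that every tame $b$ is the period cocycle of a smooth map $F_b$ with $\|dF_b\|_{\omega_P}\le C\|b\|$. On a coordinate polydisc write the boundary coordinates as $t_j=e^{2\pi i(x_j+iy_j)}$ with $y_j\ge1$. In the model~\eqref{eq:xi} write the meridians as $e^{i\theta_j}$ with $|\theta_j|\le\pi$. The real part of
\[
\Big(\exp\sum_j\big(ix_j\theta_j-y_j|\theta_j|\big)-1\Big)\xi
\]
is equivariant for the affine action of the local group. We have
\[
\int_1^\infty\theta^2e^{-2y|\theta|}\,dy\le|\theta|,\qquad
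\int_1^\infty\min(1,y|\theta|)^2\,\frac{dy}{y^2}\le C|\theta| .
\]
So on the sector $0\le x_j\le1$ both this map and its differential have $L^2(\omega_P)$ norm at most $C\|b\|$. Extend the local maps equivariantly and glue them by a partition of unity on $\Ubar$. After the polydiscs are shrunk, the lifted sectors are relatively compact in the universal cover of the real oriented blow-up of $\Ubar$ along the boundary. So only finitely many deck transformations occur on overlaps, and the claim follows.

\emph{Existence.} Subtract from $dF_b$ its projection in $L^2(\omega_P)$ onto the closure of the differentials of compactly supported sections. The result $\beta$ is closed and coclosed, hence smooth. By the first estimate its period cocycle is equivalent to $b$. By the K\"ahler identities $\alpha=2\beta^{1,0}$ is harmonic. It is square integrable and $\omega_P$ is complete, so the usual cutoff argument shows that it is closed. These arguments do not depend on the rank of the flat bundle.

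\emph{Uniqueness.} Let $\re\alpha=dF$ have period cocycle equivalent to $0$. By the second estimate there are maps $F_n$, with the same cocycle as $F$, such that $\|dF_n\|_{\omega_0}\to0$. The form $dF$ is coclosed for $\omega_0$. It is orthogonal to $df$ for every section $f$ of finite energy. Indeed, radial truncation reduces this to bounded $f$, and a divisor admits cutoff functions whose energy tends to zero. Taking $f=F-F_n$ we get $\|dF\|^2=\langle dF,dF_n\rangle\to0$.
\end{proof}

\begin{Lemma}\label{l:nat}
{\rm(a)} The harmonic form does not depend on $\Ubar$, and it commutes with pullback by algebraic maps $U'\to U$.

{\rm(b)} If $L$ is a bounded equivariant operator, the harmonic form of $Lb$ is $L\alpha$.

{\rm(c)} Suppose that $b$ is pulled back from a group $G$, and that $\gamma\in G$ commutes with the image of $\pi_1U$. Then $\gamma$ fixes the values of $\alpha$.

{\rm(d)} The boundary value $\alpha_D$ is the harmonic form of the cocycle $Pb$ of $\pi_1D^\circ$.
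\end{Lemma}

\begin{proof}
(a) Choose $\overline{U'}$ so that the map extends. Meridians go to conjugates of products of commuting meridians, so pullback of cocycles is bounded by Lemma~\ref{l:N}. Boundary coordinates pull back to monomials times units, so~\eqref{eq:nu} is preserved. Now use uniqueness. For the identity map this compares two compactifications with a common resolution.

(b) This follows from uniqueness. For (c), note that $\gamma b-b$ is the coboundary of $b(\gamma)$ on $\pi_1U$.

(d) On the fundamental group of a punctured tubular neighborhood of $D^\circ$, the cocycle $Pb$ vanishes on the central meridian, so it descends to $\pi_1D^\circ$. This operation is bounded and preserves coboundaries. It takes the periods of $\alpha$ to those of $\alpha_D$.
\end{proof}

\begin{Lemma}\label{l:fib}
Let $U^+\to U$ be the complement of disjoint sections in a smooth family of connected projective curves. If a harmonic form on $U^+$ vanishes on the fibers, then its values are fixed by the fundamental group of the fiber, and it is the pullback of its boundary value along any of the sections.
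\end{Lemma}

\begin{proof}
The map $\widetilde{U^+}\to\widetilde U$ has connected fibers, so a primitive of the form descends to $\widetilde U$. It is then invariant under deck transformations coming from the fiber. These include the meridians of the sections.
\end{proof}

\subsection{Energy as an intersection number}
For a harmonic form $\alpha=\sum\alpha_j\,dt_j$ let
$\eta=\frac i2\sum\langle\alpha_j,\alpha_l\rangle\,dt_j\wedge d\bar t_l$.
This is a closed semipositive integrable form on $U$. When $U$ is a curve, $\int_U\eta$ is the \emph{energy} of $\alpha$. By the Skoda--El~Mir theorem~\cite[III.2]{De}, $\eta$ is a closed current on $\Ubar$, with a class $[\eta]\in H^2(\Ubar;\R)$. By taking boundary values repeatedly we get a harmonic form on every open stratum of $\Ubar$.

\begin{Proposition}\label{p:class}
Let $\mathcal C\subset\Ubar$ be an irreducible algebraic curve. Take the harmonic form on the open stratum containing its generic point. Then $[\eta]\cdot\mathcal C$ is the energy of the restriction of this form to $\mathcal C$.
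\end{Proposition}

\begin{proof}
Put $h_j=\nu(|t_j|)/|t_j|$, a square integrable function on the disc. By~\eqref{eq:nu} we have $\eta\le C\sum h_j^2\,i\,dt_j\wedge d\bar t_j$.

Suppose first that $\mathcal C$ meets $U$. The majorant is $dd^c\sum\psi(|t_j|)$, where $\psi$ is radial with integrable Laplacian, so that $\psi(r)=o(|\log r|)$. Let $\varphi$ be a local potential of $\eta$. Both $\varphi$ and $\sum\psi(|t_j|)-\varphi$ are plurisubharmonic, hence locally bounded above. So the restriction of $\varphi$ to the normalization of $\mathcal C$ has zero Lelong numbers. Its Laplacian has no atoms at the boundary, and the claim follows.

By induction on the dimension, it remains to prove that $[\eta]|_D=[\eta_D]$ for a boundary component $D$. Extend a closed test form $\beta$ on $D$ to a tubular neighborhood by a retraction. Let $\Theta_\epsilon$ be Thom forms supported within distance $\epsilon$ of $D$, obtained from a fixed one by dilation. The pairing of $[\eta]|_D$ with $\beta$ is $\int\eta\wedge\Theta_\epsilon\wedge\beta$. In a chart where $D=\{t_1=0\}$, the form $\Theta_\epsilon$ has three kinds of terms.

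The term in $dt_1\wedge d\bar t_1$ is $O(\epsilon^{-2})$ and has integral $1$ on each transverse disc. It meets only the tangential part of $\eta$. That part is bounded by $C\sum_{j\ge2}h_j^2$ and converges pointwise to $\eta_D$. So this term contributes $\int_D\eta_D\wedge\beta$ in the limit.

The terms with one normal differential are $O(\epsilon^{-1})$. They contribute $O\big(\epsilon+\epsilon^{-1}\int_{|t_1|<C\epsilon}h_1\big)$, which tends to $0$ by the Cauchy--Schwarz inequality. The remaining terms are bounded, and their contribution tends to $0$ because $\eta$ is integrable.
\end{proof}

\section{Forms attached to families of stable curves}\label{s:fam}

From now on we fix an orthogonal representation $V$ of $\Lambda$ and a cocycle $b$.

\subsection{Multitwists}

\begin{Lemma}\label{l:multi}
We have $N(z)<\infty$ for every multitwist $z\in\Lambda$.
\end{Lemma}

\begin{proof}
We use Lemma~\ref{l:N} throughout. An admissible curve $a$ is a boundary curve of a piece $R$ of genus at least $30$, and $T_a$ is central in $\Lambda(R)$. So $N(T_a)<\infty$, and we may assume that $z$ involves no admissible curves.

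For a piece $\Sigma$ without admissible boundary curves put $z_\Sigma=\prod_{c\subset\partial\Sigma}T_c^{M/\phi(c)}$, where $M$ is a sufficiently divisible integer. By~\eqref{eq:twist} this is a central element of $\Lambda(\Sigma)$. It is multiplicative under cutting along non-admissible curves. The cycle~\eqref{eq:twist} of $z$ is null-homologous, so it is a combination of boundaries of the pieces into which its curves cut $S$. Hence $z^M$ is a product of powers of commuting elements $z_\Sigma$.

We may cut further until every piece is a pair of pants or a one-holed torus. Indeed, the boundary of a one-holed torus is not admissible. In a planar piece, among any three boundary orders there are two whose sum is even, and a curve enclosing these two is not admissible. For such a small piece $P$, some component $R$ of its complement has genus at least $30$. Then $z_P=z_{P\cup R}\,z_R^{-1}$, and both factors have finite $N$.
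\end{proof}

\subsection{Families}
Let $c$ be a multicurve in $S$ containing $\partial S$. Let $\Lambda_c\subset\Lambda$ be the subgroup preserving each curve of $c$ and its sides. It maps to the product of the groups $\PMod$ of the components of $S\setminus c$. Denote the image by $\overline\Lambda_c$. The kernel $Z_c$ consists of the multitwists along $c$ that lie in $\Lambda$, and it is central. Let $P_c$ be the projection onto the vectors fixed by $Z_c$. By Lemma~\ref{l:multi} the cocycle $P_cb$ vanishes on $Z_c$, so it descends to $\overline\Lambda_c$.

\begin{Definition}
A \emph{family of type $c$} is an algebraic family of pointed stable curves of constant topological type over a smooth connected quasi-projective base $U$, with a marking of one fiber by $S$ which pinches $c$. We require that a subgroup of finite index in $\pi_1U$ have monodromy in $\overline\Lambda_c$. The family is \emph{strict} if all of $\pi_1U$ does. A \emph{family over a piece} $\Sigma$ is a family of curves marked by $\Sigma$, completed by constant curves on the rest of $S$.
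\end{Definition}

By stable reduction, a power of the monodromy of each meridian is a multitwist. So for a strict family $P_cb$ pulls back to a tame cocycle. Denote its harmonic form by $\alpha_U$. For a general family we define $\alpha_U$ on $\widetilde U$ by passing to a finite cover. By Lemma~\ref{l:nat}(a) this is unambiguous and compatible with base change. A family \emph{vanishes} if $\alpha_U=0$.

\begin{Lemma}\label{l:fam}
{\rm(a)} Changing the marking by $\gamma\in\Lambda$ replaces $\alpha_U$ with $\gamma\alpha_U$. Elements of $\Lambda_c$ that are trivial on the non-constant components fix the values of $\alpha_U$.

{\rm(b)} The form $\alpha_U$ does not depend on the constant components. It does not change if further curves are pinched in them.

{\rm(c)} Suppose that a strict family extends, as a family of stable curves, across an open stratum $T$ of $\Ubar$. Then the boundary value of $\alpha_U$ on $T$ is the form $\alpha_T$ of the limiting family.
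\end{Lemma}

\begin{proof}
Part (a) follows from Lemma~\ref{l:nat}(b),(c) and the formula for $b(\gamma\delta\gamma^{-1})$. In (b) and (c), let $c'\supset c$ be the new type. In case (c), the meridians of $T$ lift to $Z_{c'}$. In both cases the relevant monodromy lifts virtually to $\Lambda_{c'}$, where $Z_{c'}$ is central. By Lemma~\ref{l:nat}(c), the group $Z_{c'}$ fixes the values of $\alpha_U$, respectively of its boundary value. So this form equals its image under $P_{c'}$, which is the harmonic form of $P_{c'}b$.
\end{proof}

If the family extends over $\Ubar$, Proposition~\ref{p:class} now says that $[\eta]\cdot\mathcal C$ is the energy of the family of stable curves over an open subset of $\mathcal C$.

\section{Families that leave a large subsurface at rest}\label{s:room}

\subsection{Two kinds of energy}
Let $Y$ be a piece with a boundary curve $C$. Suppose that the component $R$ of $S\setminus Y$ adjacent to $C$ has genus at least $10$. Take a hub $Q\subset R$ at $C$ with legs $x_1,\dots,x_r$ of order $0$ and one more leg $C'$. Capping the $x_i$ in $Y\cup Q$ gives back $Y$, with $C'$ in place of $C$. Fix a marked complex structure of finite type on the interior of $Y$. The configuration space of $r$ points in it is then a strict family over $Y\cup Q$, by Lemma~\ref{l:lift}(b). For $r=1$ denote its energy by $e(Y,C)$. By Lemmas~\ref{l:hub} and~\ref{l:fam}(a) it does not depend on $Q$.

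Next let $A$ be a curve with a chosen side. Suppose that the component of $S\setminus A$ on this side has genus at least $10$. Take a hub at $A$ with three legs, two of them of order $0$. Then $\cM_{0,4}$ is a strict family over this hub. Denote its energy by $\varepsilon(A)$. It too is independent of the hub.

\begin{Lemma}\label{l:eps}
{\rm(a)} Let $Y$ as above be a pair of pants with boundary $A,B,C$. Let $A$ and $B$ face $Y$, and let $C$ face $R$. Then
$e(Y,C)=\varepsilon(A)+\varepsilon(B)-\varepsilon(C)$.
The class $[\eta]\in H^2(\Mbar_{0,5})$ of the family of two points in $Y$ is determined by $\varepsilon(A),\varepsilon(B),\varepsilon(C)$.

{\rm(b)} The number $\varepsilon(C)$ is the same for all non-separating curves $C$ and both of their sides.
\end{Lemma}

\begin{proof}
(a) View $\Mbar_{0,5}$ as $\mathbb P^1\times\mathbb P^1$ blown up at the three points where both $x_i$ meet a puncture. The exceptional curves $E_A,E_B,E_C$ have energies $\varepsilon(A),\varepsilon(B),\varepsilon(C)$. Let $\Delta_1$ be the boundary curve along which $x_1$ moves while $x_2$ sits at $C'$. Define $\Delta_2$ symmetrically, and let $\Delta_{12}$ be the proper transform of the diagonal. Each of these three has energy $e(Y,C)$. The classes $E_A,E_B,E_C,\Delta_1,\Delta_2$ form a basis of $H_2$, and
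\[
\Delta_{12}=\Delta_1+\Delta_2+E_C-E_A-E_B .
\]
Apply Proposition~\ref{p:class}.

(b) On the opposite side of $C$ take a hub $Y$ with two legs $A,B$, where $B$ has order $0$. If $Q$ is the hub defining $e(Y,C)$, then $Y\cup Q$ is a hub at $A$ with two legs of order $0$. So $e(Y,C)=\varepsilon(A)$, and (a) gives $\varepsilon(C)=\varepsilon(B)$. Every non-separating curve with a side of order $0$ is a leg of a two-legged hub at a fixed boundary curve of $S$. By Lemma~\ref{l:hub}, all such curves are equivalent under $\Lambda$.
\end{proof}

\subsection{The residue computation}

\begin{Proposition}\label{p:key}
If the chosen side of $A$ has genus at least $20$, then $\varepsilon(A)=0$.
\end{Proposition}

\begin{proof}
Let $\Sigma$ be a hub at $A$ with legs $x_1,x_2$ of order $0$ and a leg $p$ of order $\mu$. Let $\alpha_0$ be the form on $\cM_{0,4}$, with coordinate $\sigma$ given by $(A,x_1,x_2,p)=(0,1,\sigma,\infty)$. Fix $\sigma_0$ and a marking of this sphere by $\Sigma$. We show that $\alpha_0$ vanishes at this point.

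Let $G\subset\Lambda$ consist of the classes that preserve $\Sigma$ and are trivial in $\PMod(\Sigma)$. Let $\Pi$ be the projection onto the vectors fixed by $G$. By Lemma~\ref{l:fam}(a) we have $\Pi\alpha_0=\alpha_0$.

\emph{Step 1: the vectors $\rho(m)$.}
For $m\in\Z$ attach to $\Sigma$ a hub at $p$ with legs $z,y$ of orders $m,\mu-m$. The union is a sphere with five holes, and $\cM_{0,5}$ is a strict family over it. Let $\alpha$ be its form. Use the coordinates
\[
(z,y,A,x_1,x_2)=(0,\ \infty,\ 1,\ 1+s,\ 1+\sigma s).
\]
Take small $s\neq0$ and $\sigma$ near $\sigma_0$, on the sheet where $p$ is being pinched and $\Sigma$ has the chosen marking. The monodromy around $s=0$ lies in $G$. So $\Pi\alpha$ extends holomorphically across $s=0$, where it restricts to $\alpha_0$. Put
\[
\rho(m)=\Pi\alpha(\partial_s)\big|_{s=0,\ \sigma=\sigma_0}.
\]
Two hubs at $p$ with the same orders differ by an element of $G$. So $\rho(m)$ depends only on $m$.

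\emph{Step 2: $\rho$ is bounded.}
Our family is the family of two points in a pair of pants with boundary $A,z,C$, where $z$ and $C$ are non-separating. By Lemma~\ref{l:eps}, its class $[\eta]$ does not depend on $m$. Let $r=\min(1,|\sigma_0|^{-1})$. The mean value inequality gives
\[
\pi r^2\|\rho(m)\|^2\le\int_{|s|<r}\|\Pi\alpha(\partial_s)\|^2\le[\eta]\cdot\overline{\{\sigma=\sigma_0\}} .
\]

\emph{Step 3: exchanging $z$ and $y$.}
Inversion of the sphere gives the coordinates $\tilde s=-s/(1+s)$ and $\tilde\sigma=\sigma(1+s)/(1+\sigma s)$. Along $s=0$ we have $\partial_s=-\partial_{\tilde s}+\sigma(1-\sigma)\partial_{\tilde\sigma}$. Therefore
\begin{equation}\label{eq:two}
\rho(m)+\rho(\mu-m)=\sigma_0(1-\sigma_0)\,\alpha_0(\partial_\sigma)\big|_{\sigma_0}.
\end{equation}

\emph{Step 4: doubling.}
Let $|m|$ be large. Attach to $\Sigma$ a hub at $p$ with legs $z_1,z_2,z_3$ of orders $m,m,\mu-2m$. These are not admissible. On $\cM_{0,6}$ use the coordinates
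\[
(z_1,z_2,z_3,A,x_1,x_2)=(0,\ 1,\ \infty,\ u,\ u+t,\ u+\sigma t).
\]
By both parts of Lemma~\ref{l:lift}, the family becomes strict after base change to a finite cover $T$ of the $u$-line $\C\setminus\{0,1\}$. Let $\alpha'$ be its form.

Consider the region where $u\in T$, $\sigma$ is near $\sigma_0$, and $t\ne0$ is small in terms of $u$. Its monodromy lies in $G$. So $\Pi\alpha'$ is single-valued there and extends across $t=0$. Thus
\[
f=\Pi\alpha'(\partial_t)\big|_{t=0,\ \sigma=\sigma_0}
\]
is a holomorphic function on $T$.

At a puncture of $T$ over $u=0$, with ramification index $w$, use the chart $(u^{1/w},s,\sigma)$ with $s=t/u$. The family extends over this chart, and so does $\Pi\alpha'$. On the divisor $u=0$ we find the family of Step 1, for a hub whose leg $z$ is $z_1$. Since $u\partial_t=\partial_s$, Lemma~\ref{l:fam}(c) gives $uf\to\rho(m)$. In the same way $(u-1)f\to\rho(m)$ at the punctures over $1$. At a puncture over $\infty$ use the chart $(u^{-1/w},s,\sigma)$. Now the leg $z$ encloses $z_1$ and $z_2$, so it has order $2m$, and $uf\to\rho(2m)$. The residue theorem for $f\,du$ on the compactification of $T$ gives
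\[
\rho(2m)=2\rho(m).
\]

Iterating this and using Step 2, we get $\rho(m)=0$ for all large $|m|$. By~\eqref{eq:two}, $\alpha_0$ vanishes at the chosen point.
\end{proof}

\subsection{Pushing a curve of order zero}

\begin{Proposition}\label{p:push}
If the component $R$ of $S\setminus Y$ adjacent to $C$ has genus at least $30$, then $e(Y,C)=0$ for every marked complex structure on $Y$.
\end{Proposition}

\begin{proof}
Let $\overline Y$ be the compact Riemann surface. Compactify the space of three points in $Y$ by pointed stable curves. The result $\Ubar$ is an iterated blow-up of $\overline Y^3$ along smooth centers, as in~\cite{FM}. The kernel of $H_2(\Ubar)\to H_2(\overline Y^3)$ is spanned by curves in the fibers. The fibers are products of spaces $\Mbar_{0,j}$, so the kernel is spanned by their one-dimensional boundary strata~\cite{Ke}.

Along such a stratum a single sphere with four holes varies. At least two of its holes lead to trees carrying only points $x_i$, so they have order $0$. We can choose two such holes, and a third one on whose side $C'$ lies. These three are joined to each other through $R\setminus Q$. So the sphere is a hub at its fourth hole $A$, and its energy is $\varepsilon(A)=0$. Hence $[\eta]$ vanishes on the kernel.

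For nonempty $I\subset\{1,2,3\}$ let $\Delta_I\subset\Ubar$ be a curve along which the points $x_i$, $i\in I$, run over $\overline Y$ together, on a fixed rational tail if $|I|>1$. The other points stay on a fixed rational tail at $C'$. Each $\Delta_I$ has energy $e(Y,C)$. The image of $\sum(-1)^{|I|}\Delta_I$ in $\overline Y^3$ is, up to sign, the modified diagonal of~\cite{GS}. It is null-homologous because its projections to all pairs of factors are. So $0=(-3+3-1)\,e(Y,C)$.
\end{proof}

\subsection{From pushes to arbitrary families}

\begin{Proposition}\label{p:room}
Let $\Sigma$ be a piece whose complement has a component $R$ of genus at least $30$. Every family of smooth curves over $\Sigma$ with monodromy in the image of $\Lambda(\Sigma)$ vanishes.
\end{Proposition}

\begin{proof}
Let $C$ be a common boundary curve of $\Sigma$ and $R$. Take a hub $Q\subset R$ at $C$ with legs $x,C'$, where $x$ has order $0$. The total space $U^+$ of the family of punctured curves over $U$ is the base of a strict family over $\Sigma\cup Q$. By Proposition~\ref{p:push}, its form vanishes on the fibers of $U^+\to U$. Its boundary value along the section $x=C'$ is $\alpha_U$. By Lemma~\ref{l:fib}, the values of $\alpha_U$ are fixed by all elements of $\Lambda(\Sigma\cup Q)$ that push $x$. By Lemma~\ref{l:fam}(a) they are also fixed by $\Lambda(R)$.

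Choose a curve $d\subset R$ that meets $Q$ in one arc from $x$ to $C'$. We can make $d$ admissible by twisting it along a curve of winding number $\pm1$ in $R\setminus Q$ that it crosses once. The surface $\Sigma'=\Sigma\cup_CR$, glued along $C$ only, is obtained from $R$ by attaching bands $B_1,\dots,B_q$ at $C$. Push $x$ along a simple loop in $Q\cup B_i$ that runs once over $B_i$ and avoids $d$. This takes $d$ to an admissible curve $d_i\subset R\cup B_i$ which runs once over $B_i$. The twist $T_{d_i}$ is a conjugate of $T_d$ by a push, so it fixes the values of $\alpha_U$.

By the theorem of Calderon and Salter, applied to one band at a time, $\Lambda(\Sigma')$ fixes the values of $\alpha_U$. Let $\Pi$ be the projection onto the closed span of their real and imaginary parts. Then $\alpha_U$ is the harmonic form of $\Pi b$. On $\Lambda(\Sigma')$ this cocycle is a homomorphism to a vector space, so it is zero by Randal-Williams' theorem. Since the monodromy lifts to $\Lambda(\Sigma')$, we get $\alpha_U=0$.
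\end{proof}

\section{Proofs}\label{s:proofs}

\subsection{From small pieces to the stratum}
Let $\Sigma$ be a piece of genus $k$ with $\ell$ boundary curves, none of them admissible. Let $W\subset\Mbar_{k,\ell}$ be the locus defined by their orders. A family over $\Sigma$ is \emph{flat} if its curves lie in $W$ and the marking identifies the framing of the differential with $\phi|_\Sigma$ up to free homotopy. By Lemma~\ref{l:lift}(a), the condition on the monodromy then holds automatically.

\begin{Proposition}\label{p:flat}
Every flat family vanishes.
\end{Proposition}

\begin{proof}
We use induction on $3k-3+\ell$. It suffices to treat a family over a curve $T$. By (W1), its image lies in an irreducible component $W_0$ of the closure of $W$ whose general curve is smooth. Choose a smooth projective $\Ubar$ with a generically finite map onto $W_0$ and a family of stable curves, smooth outside a simple normal crossing divisor. By Lemma~\ref{l:lift}(a) we may assume that, for every flat marking, the monodromy over $U$ lies in the image of $\Lambda(\Sigma)$.

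A finite cover of an open subset of $T$ lifts to $\Ubar$. Its marking extends to a flat marking of the nearby smooth fibers. By Lemma~\ref{l:fam}(c) it is enough to prove that $\alpha_U=0$.

\emph{Step 1: small pieces.}
Let $k\le3$ and $\ell\le8$. The complement of $\Sigma$ has at most $8$ components, and their genera add up to at least $g-3-7\ge240$. So Proposition~\ref{p:room} applies. From now on $k\ge4$ or $\ell\ge9$.

\emph{Step 2: curves along which a non-admissible curve is pinched.}
Let $\mathcal C\subset\Ubar$ be an irreducible curve whose general fiber has a non-admissible node. We claim that $[\eta]\cdot\mathcal C=0$. Pass to a finite cover $\mathcal C'$ of an open subset, over which the blocks are labeled. By (W2), each of the $J$ blocks forms a flat family over a piece of smaller complexity without admissible boundary curves. Let the blocks vary independently. This gives a family over $(\mathcal C')^J$. Its form vanishes along each factor, by Lemma~\ref{l:fam}(b) and the induction hypothesis. So it is zero, and we restrict it to the diagonal.

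\emph{Step 3: two boundary curves $x,x'$ have order $0$.}
Then $\ell\ge3$, since $\ell=2$ would force $k=1$. The locus $W_0$ is the full preimage of a locus $W_0'\subset\Mbar_{k,\ell-1}$ under forgetting $x$. So we may take for $\Ubar$ a resolution of the universal curve over a generically finite cover of $W_0'$. The general fiber of $\Ubar$ over this cover is homologous to a sum of curves lying over a point where $x'$ has collided with a third marked point. This collision produces a non-admissible node. By Step 2, the form $\alpha_U$ vanishes on the fibers. The collision of $x$ with $x'$ also produces a non-admissible node, so the boundary value along the section $x=x'$ is zero. By Lemma~\ref{l:fib} we get $\alpha_U=0$.

\emph{Step 4: at most one boundary curve has order $0$.}
Let $d=\dim\Ubar\ge2k-3+\ell$, and let $H$ be the pullback of $\kappa_1$. By the theorem of Graber and Vakil, $H^{d-1}$ is a rational combination of curves in $\Ubar$ along which the fiber has
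\[
L\ge d-k\ge k+\ell-3
\]
components. We show that such a fiber has a non-admissible node.

Suppose not. Let a component $v$ have geometric genus $g_v$ and $n_v$ branches of nodes. By (W2), the orders of its marked points add up to $s_v=2g_v-2+n_v$. By stability $v$ has a marked point. Hence $L\le\ell$, so $k\le3$, $\ell\ge9$ and $L\ge6$. In particular $n_v\geq1$ and $s_v\ge-1$ for all $v$. At most $\ell-L\le3-k$ components carry more than one marked point. The others have $s_v\ge0$ by stability, and at most one of them has $s_v=0$. Therefore
\[
2k-2=\sum_vs_v\ge\big(L-(3-k)-1\big)-(3-k).
\]
This says that $L\le5$, a contradiction.

Step 2 now gives $[\eta]\cdot H^{d-1}=0$. The class $H$ is represented by a smooth semipositive form which is positive on a dense open set. Since $\eta\ge0$, it follows that $\eta=0$.
\end{proof}

\subsection{Remaining proofs}

\begin{proof}[Proof of Theorem~\ref{th:main}]
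Let $S$ be a surface in $\cH$ with small discs around the zeros removed, and let $\phi$ be its horizontal framing. The group $\Gamma_\cH$ is finitely generated because $\cH$ is quasi-projective. By the theorem of Calderon and Salter, it contains the image of $\Lambda$. Take a cocycle of $\Gamma_\cH$ and pull it back to a cocycle $b$ of $\Lambda$. The boundary twists act trivially, so $P_{\partial S}b=b$.

Label the zeros, projectivize, and pass to a connected finite cover $U$ which is a manifold. This is a flat family over $S$, and we may assume that it is strict. By Proposition~\ref{p:flat} its harmonic form is zero. So the cocycle is a pointwise limit of coboundaries on the image of $\pi_1U$, which has finite index in $\Gamma_\cH$. Shalom's theorem gives property (T).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:exp}]
Both statements hold for every finitely generated group with property (T) and its finite transitive actions, see~\cite[\S1.3, \S1.7, \S6.1]{BHV}.
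\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:forni}]
Let $\cH^+$ be obtained from $\cH$ by marking one more regular point $x$. Choose preimages $\hat x,\hat z\in\widehat X$ of $x$ and of a zero. The triples $(\widehat X\to X,\hat x,\hat z)$ vary in a finite cover of $\cH^+$. Its monodromy group $E$ has finite index in $\Gamma_{\cH^+}$, so it has property (T). Each $\gamma\in E$ has a unique lift $\hat\gamma$ fixing $\hat x$, and this lift fixes $\hat z$. For an arc $\delta$ from $\hat z$ to $\hat x$, the formula
\[
b(\gamma)=[\hat\gamma\delta-\delta]\in H_1(\widehat X;\R)
\]
defines a cocycle of $E$.

Moving $\hat x$ along a loop gives an element of $E$ that acts trivially on $H_1(\widehat X;\R)$. On this element $b$ equals the class of the loop, up to sign. These classes span the homology. If the Forni subspace $F$ were nonzero, $b$ would project to a cocycle in the orthogonal representation $F^*$ which is nonzero on an element acting trivially. Such a cocycle is not a coboundary, contrary to property (T).
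\end{proof}

\section{Further questions}\label{s:q}

Our argument concerns Abelian differentials only. Section~\ref{s:hodge} applies to any stratum, but the rest uses the generation and monodromy theorems of~\cite{CS}, whose analogues for line fields would be needed.

\begin{Question}
Do the monodromy groups of non-hyperelliptic components of strata of quadratic differentials have property {\rm(T)} in large genus?
\end{Question}

We also say nothing about the kernel of the map from the orbifold fundamental group of $\cH$ onto $\Gamma_\cH$. Finally, the proof gives no value for the spectral gap in Corollary~\ref{cor:exp}. The universality conjectured in~\cite{DGZZ} suggests the following.

\begin{Question}
Is the spectral gap of the $\operatorname{SL}(2,\R)$-action bounded below uniformly over all non-hyperelliptic components $\cH$ of large genus, and over their covers defined by subgroups of finite index in $\Gamma_\cH$?
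\end{Question}

\begin{thebibliography}{BCGGM}

\bibitem[AEM]{AEM} A.~Avila, A.~Eskin, M.~M\"oller, \emph{Symplectic and isometric $SL(2,\R)$-invariant subbundles of the Hodge bundle}, J. Reine Angew. Math. 732 (2017).

\bibitem[BCGGM]{BCGGM} M.~Bainbridge, D.~Chen, Q.~Gendron, S.~Grushevsky, M.~M\"oller, \emph{Compactification of strata of Abelian differentials}, Duke Math. J. 167 (2018).

\bibitem[BHV]{BHV} B.~Bekka, P.~de la Harpe, A.~Valette, \emph{Kazhdan's property (T)}, Cambridge University Press, 2008.

\bibitem[Br]{Br} M.~Bridson, \emph{Semisimple actions of mapping class groups on CAT(0) spaces}, in: Geometry of Riemann surfaces, LMS Lecture Note Ser. 368, 2010.

\bibitem[CS]{CS} A.~Calderon, N.~Salter, \emph{Framed mapping class groups and the monodromy of strata of Abelian differentials}, J. Eur. Math. Soc. 25 (2023); arXiv:2002.02472.

\bibitem[Co]{Co} M.~Cornalba, \emph{On the projectivity of the moduli spaces of curves}, J. Reine Angew. Math. 443 (1993).

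\bibitem[DGZZ]{DGZZ} V.~Delecroix, \'E.~Goujard, P.~Zograf, A.~Zorich, \emph{Large genus asymptotic geometry of random square-tiled surfaces and of random multicurves}, Invent. Math. 230 (2022); arXiv:2007.04740.

\bibitem[De]{De} J.-P.~Demailly, \emph{Complex analytic and differential geometry}, online book.

\bibitem[FMZ]{FMZ} G.~Forni, C.~Matheus, A.~Zorich, \emph{Square-tiled cyclic covers}, J. Mod. Dyn. 5 (2011).

\bibitem[FM]{FM} W.~Fulton, R.~MacPherson, \emph{A compactification of configuration spaces}, Ann. of Math. 139 (1994).

\bibitem[GV]{GV} T.~Graber, R.~Vakil, \emph{Relative virtual localization and vanishing of tautological classes on moduli spaces of curves}, Duke Math. J. 130 (2005); arXiv:math/0309227.

\bibitem[GS]{GS} B.~Gross, C.~Schoen, \emph{The modified diagonal cycle on the triple product of a pointed curve}, Ann. Inst. Fourier 45 (1995).

\bibitem[KKN]{KKN} M.~Kaluba, D.~Kielak, P.~Nowak, \emph{On property (T) for $\operatorname{Aut}(F_n)$ and $\operatorname{SL}_n(\Z)$}, Ann. of Math. 193 (2021).

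\bibitem[Ke]{Ke} S.~Keel, \emph{Intersection theory of moduli space of stable $n$-pointed curves of genus zero}, Trans. Amer. Math. Soc. 330 (1992).

\bibitem[KZ]{KZ} M.~Kontsevich, A.~Zorich, \emph{Lyapunov exponents and Hodge theory}, arXiv:hep-th/9701164.

\bibitem[KS]{KS} N.~Korevaar, R.~Schoen, \emph{Global existence theorems for harmonic maps to non-locally compact spaces}, Comm. Anal. Geom. 5 (1997).

\bibitem[LL]{LL} A.~Landesman, D.~Litt, \emph{Canonical representations of surface groups}, Ann. of Math. 199 (2024).

\bibitem[Ma]{Ma} M.~Magee, \emph{On Selberg's eigenvalue conjecture for moduli spaces of abelian differentials}, Compos. Math. 155 (2019); arXiv:1609.05500.

\bibitem[Mo]{Mo} N.~Mok, \emph{Harmonic forms with values in locally constant Hilbert bundles}, J. Fourier Anal. Appl., special issue (1995).

\bibitem[No]{No} P.~Nowak, \emph{Property (T) and nonlinearity of mapping class group quotients}, arXiv:2609.12196.

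\bibitem[PW]{PW} A.~Putman, B.~Wieland, \emph{Abelian quotients of subgroups of the mapping class group and higher Prym representations}, J. Lond. Math. Soc. 88 (2013).

\bibitem[RW]{RW} O.~Randal-Williams, \emph{Homology of the moduli spaces and mapping class groups of framed, $r$-Spin and Pin surfaces}, J. Topol. 7 (2014); arXiv:1001.5366.

\bibitem[Sh]{Sh} Y.~Shalom, \emph{Rigidity of commensurators and irreducible lattices}, Invent. Math. 141 (2000).

\bibitem[Ti]{Ti} K.~Timmerscheidt, \emph{Mixed Hodge theory for unitary local systems}, J. Reine Angew. Math. 379 (1987).

\bibitem[Ya]{Ya} Yang, \emph{A complete classification of Kazhdan's property (T) and virtual first Betti numbers for mapping class groups}, preprint (2026), Hexagon:2612.01223, as cited in arXiv:2612.44444.

\bibitem[Zu]{Zu} S.~Zucker, \emph{Hodge theory with degenerating coefficients: $L_2$ cohomology in the Poincar\'e metric}, Ann. of Math. 109 (1979).

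\end{thebibliography}

\end{document}
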